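# Homotopy Classes of Homomorphisms from $\mathcal O_\infty$ to Simple Nuclear $C^*$-Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The unital homomorphisms from $\mathcal O_\infty$ to a properly infinite unital $C^*$-algebra $B$ are classified up to homotopy, and up to approximate unitary equivalence through $U_0(B)$, by the kernel $N(B)$ of $U(B)/U_0(B)\to K_1(B)$. We prove that this obstruction persists for simple nuclear $B$, whatever the $K$-theory. Given a unital Kirchberg algebra $A$ and a countable abelian group $G$, we construct a simple separable nuclear properly infinite algebra $B$, unitally $KK$-equivalent to $A$, such that $N(B)$ contains $G$.

## 0. Introduction

In [LP], Lin and Phillips proved that any two unital homomorphisms from $\mathcal O_\infty$ to a purely infinite simple $C^*$-algebra are approximately unitarily equivalent. Phillips [Ph] replaced the sequence of unitaries by a continuous path, and a theorem of Gabe [Ga] gives such a path for an arbitrary unital target $B$. When $B$ is purely infinite and simple, the path can be started at $1$, so that the homomorphisms are also homotopic. We call this the strong form of the theorem. In this paper we determine when the strong form holds, and we show that it fails for simple nuclear targets.

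Blanchard, Rohde and Rørdam [BRR] showed that the two homomorphisms are homotopic when $B$ is $K_1$-injective, that is, when the group
$$N(B)=\ker\big(U(B)/U_0(B)\to K_1(B)\big)$$
is trivial. They asked whether every properly infinite unital algebra has this property. Ravnanger, Rørdam and Toyota [RRT] have recently answered no. They prove that $N(B)$ is nontrivial for $\mathcal O_\infty*\mathcal O_\infty$ and for some nuclear $C(X)$-algebra, but they obtain neither a simple example nor further information about the group. Toms [To] has constructed a simple nuclear algebra which is not $K_1$-injective. It is stably finite, so it contains no copy of $\mathcal O_\infty$.

Our main result is Theorem 4.2. For every unital Kirchberg algebra $A$ and every countable abelian group $G$, there is a **simple, separable, nuclear**, properly infinite unital algebra $B$ which is unitally $KK$-equivalent to $A$ and satisfies $G\subset N(B)$. Theorem 4.1, which follows quickly from [BRR] and [Ga], identifies $N(B)$ with the set of homotopy classes of unital homomorphisms $\mathcal O_\infty\to B$. Thus pure infiniteness cannot be weakened to infiniteness in the strong form, even for simple nuclear algebras with prescribed $K$-theory. In particular, there is a simple nuclear properly infinite algebra with zero $K$-theory whose unitary group has infinitely many components.

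The proof has two parts. The first builds on two ideas found in [RRT]: to use the field of GNS spaces over a state space, and to apply a fixed point argument to states minimizing $a^*a$. We add constant sections, as in the example of Dixmier and Douady [DD], and a circle action. This turns the fixed point argument into a degree with values in $G$. The second part replaces the resulting algebra by a simple one of the same asymptotic homotopy type. It uses generalized inductive limits [BK] and asymptotic homotopy lifting [CS], [Sh].

Section 1 fixes notation and records the results we quote. Section 2 contains the degree argument, and Section 3 the passage to a simple algebra. The last section contains the two theorems and their consequences.

## 1. Preliminaries

In this section we define the invariant of a pair of homomorphisms and collect the known results that we need.

**1.1 Notation.** The standard generators of $\mathcal O_\infty$ are $t_1,t_2,\dots$. We write $U_0(B)$ for the identity component of the unitary group $U(B)$, and $S(B)$ for the state space. A Kirchberg algebra is a separable nuclear purely infinite simple $C^*$-algebra. Inner products are linear in the second variable, and $\theta_{F,F'}$ is the operator $F\langle F',\cdot\,\rangle$. "Ucp" means unital and completely positive. A map $\varphi$ is *$(K,\varepsilon)$-multiplicative* if $\|\varphi(cd)-\varphi(c)\varphi(d)\|\le\varepsilon$ for all $c,d\in K$.

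**1.2 Lemma** ([BRR], Lemma 2.4). *Let $B$ be a unital $C^*$-algebra.*

1. *If $v\in B$ is a partial isometry and $1-v^*v$ and $1-vv^*$ are properly infinite and full, then there is a unitary $u$ with $uv^*v=v$ and $[u]=0$ in $K_1(B)$.*
2. *If a unitary $u$ with $[u]=0$ in $K_1(B)$ commutes with a projection $p$, and $p$ and $1-p$ are properly infinite and full, then $u\in U_0(B)$.*

**1.3 Definition.** Let $\varphi,\psi:\mathcal O_\infty\to B$ be unital homomorphisms. By Lemma 1.2(1) there is a unitary $u$ with $[u]=0$ in $K_1(B)$ and
$$u\varphi(t_1t_1^*)u^*=\psi(t_1t_1^*).$$
Let $\delta(\varphi,\psi)\in N(B)$ be its class. By Lemma 1.2(2), this does not depend on $u$.

It is immediate that $\delta(\varphi,\chi)=\delta(\psi,\chi)\delta(\varphi,\psi)$. If the class of $u$ lies in $N(B)$, then it equals $\delta(\varphi,\mathrm{Ad}(u)\circ\varphi)$. Also, $\delta(\varphi,\psi)=1$ exactly when the projections $\varphi(t_1t_1^*)$ and $\psi(t_1t_1^*)$ are homotopic.

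**1.4 Theorem** ([Ga], Theorem B). *Let $A$ be a unital Kirchberg algebra, let $B$ be a unital $C^*$-algebra, and let $\varphi,\psi:A\to B$ be unital homomorphisms with the same class in $KK(A,B)$. Then there is a continuous path $(u_t)_{t\ge0}$ in $U(B)$ such that $\mathrm{Ad}(u_t)\circ\varphi\to\psi$ pointwise.*

Gabe assumes that the maps are nuclear, full and strongly $\mathcal O_\infty$-stable, which is automatic here. For $A=\mathcal O_\infty$ the hypothesis on $KK$-classes is also automatic, because $\mathbb C\to\mathcal O_\infty$ is a $KK$-equivalence.

**1.5 Facts.** We use the following results on Kirchberg algebras.

1. Every separable unital nuclear $C^*$-algebra embeds unitally in $\mathcal O_2$ [KP].
2. For every countable abelian group $G$ there is a unital Kirchberg algebra $D$ with $(K_0(D),[1])\cong(G,0)$ ([Rr], Section 4.3). A unital Kirchberg algebra with $[1]=0$ contains $\mathcal O_2$ unitally [Cu].
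3. If $D$ is a unital Kirchberg algebra, the natural map $\pi_1(U(D))\to K_0(D)$ is an isomorphism [Zh]. It takes the loop of scalars to $[1_D]$.

**1.6 Asymptotic morphisms.** See [CH]. An asymptotic morphism from $C$ to $B$ is a homomorphism $C\to C_b([1,\infty),B)/C_0([1,\infty),B)$. If it is unital and $C$ is separable and nuclear, it is represented by a continuous family $(\alpha_t)$ of ucp maps. The composite of two homotopy classes is represented by $\alpha_{r(t)}\circ\beta_t$, for any $r$ growing fast enough.

A unital asymptotic morphism induces compatible homomorphisms on $U/U_0$ and on $K_1$, by sending $u$ to the polar part of $\alpha_t(u)$ for large $t$. These maps are functorial and homotopy invariant. Hence a unital asymptotic homotopy equivalence induces an isomorphism of the groups $N$. Between separable nuclear algebras it is also a $KK$-equivalence preserving the class of the identity.

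## 2. A degree obstruction

In this section we construct a nuclear algebra $C$ which has all the properties we want except simplicity. The technical point is Proposition 2.4.

**2.1 Construction.** Let $D$ be a unital Kirchberg algebra, unitally represented on a separable Hilbert space $H$. For $v\in H$ put $\omega_v(a)=\langle v,av\rangle$, and let
$$X=\{(v,\omega)\in H\times S(D):\ \omega-\omega_v\ge0\}.$$
With the product of the weak and weak* topologies, $X$ is compact and metrizable. For $F=(a,\zeta)$ and $F'=(a',\zeta')$ in $C(X,D\oplus H)$, define
$$
\begin{aligned}
\langle F,F'\rangle(v,\omega)&=(\omega-\omega_v)(a^*a')+\langle av+\zeta,\,a'v+\zeta'\rangle\\
&=\omega(a^*a')+\langle av,\zeta'\rangle+\langle\zeta,a'v\rangle+\langle\zeta,\zeta'\rangle ,
\end{aligned}
$$
where $a,a',\zeta,\zeta'$ are evaluated at $(v,\omega)$. The first line shows that this form is positive, and the second that its values are continuous functions.

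Let $E$ be the Hilbert $C(X)$-module obtained by separation and completion. We identify $\zeta\in H$ with the constant section $(0,\zeta)$. The formula $d(a,\zeta)=(da,d\zeta)$ embeds $D$ in $\mathcal L(E)$.

The circle acts on $E$ by
$$\gamma_z(a,\zeta)(v,\omega)=\big(za(zv,\omega),\,\zeta(zv,\omega)\big).$$
This action commutes with $D$, fixes $H$, and satisfies $\langle\gamma_zF,\gamma_zF'\rangle(v,\omega)=\langle F,F'\rangle(zv,\omega)$. It therefore induces an action on $\mathcal K(E)$. Let $E^\gamma\subset E$ and $I\subset\mathcal K(E)$ be the fixed points. Since $\mathcal K(E)$ is separable and Morita equivalent to $C(X)$, the algebra $I$ is separable and nuclear. Moreover $DI+ID\subset I$, and $D+I$ leaves $E^\gamma$ invariant.

The section $\eta=(1,0)$ satisfies $\langle\eta,\eta\rangle=1$ and $\gamma_z\eta=z\eta$. So $P=\theta_{\eta,\eta}$ is a projection in $I$. Fix a nonunitary isometry $s\in D$ and a unit vector $\xi\in H$ with $s^*\xi=0$. Put $P'=sPs^*$ and $\lambda=\lambda(r)=e^{2\pi ir}$, and define a loop of unitaries in $1+I$ by
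$$w(r)=\big(1+(\lambda-1)P\big)\big(1+(\lambda-1)P'\big)^*,\qquad 0\le r\le1 .$$
Since $P'\xi=0$, we have $w(r)\xi=\big((\lambda-1)\langle v,\xi\rangle1,\ \xi\big)$.

**2.2 Lemma.** *Let $s_1,s_2,\ldots\in D$ be isometries with orthogonal ranges. Then $\frac1n\sum_{i=1}^n s_i^*ks_i\to0$ for every $k\in\mathcal K(E)$.*

*Proof:* The averaging maps are contractions, so we may assume $k=\theta_{F,F'}$. On the fiber of $E$ at $x\in X$, the operator $\sum_i s_i^*ks_i$ has norm at most
$$\sum_i\|s_i^*F(x)\|\,\|s_i^*F'(x)\|\le\|F\|\,\|F'\|,$$
because $\sum_i s_is_i^*\le1$. ∎

**2.3 Definition.** Let $\mathcal V$ be the Banach space of continuous maps $F=(a,\zeta):[0,1]\times\mathbb T\times X\to D\oplus H$ such that
$$a(r,y,zv,\omega)=\bar z\,a(r,y,v,\omega),\qquad \zeta(r,y,zv,\omega)=\zeta(r,y,v,\omega)$$
for $z\in\mathbb T$, and such that $a=0$ when $r\in\{0,1\}$. Note that then also $a=0$ when $v=0$. We call $F$ *nonvanishing* if $\langle F,F\rangle>0$ at every point.

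For a loop $g:\mathbb T\to U(D)$ based at $1$, put
$$F^g=g(y)w(r)\xi=\big((\lambda-1)\langle v,\xi\rangle g(y),\ g(y)\xi\big).$$
This is a nonvanishing element of $\mathcal V$. We write $F^1$ when $g$ is the constant loop.

**2.4 Proposition.** *If $F^g$ and $F^1$ are joined by a path of nonvanishing elements of $\mathcal V$, then the class of $g$ in $K_0(D)$ is a multiple of $[1_D]$.*

*Proof:* Let $(F_t)_{0\le t\le1}$ be such a path, taken to be constant near both ends. Choose $\varepsilon>0$ with $\langle F_t,F_t\rangle\ge4\varepsilon$ everywhere; necessarily $\varepsilon\le1/4$. Let $K\subset D\oplus H$ be the compact set of all values of all the $F_t$. Write $m(a)=\min\operatorname{sp}(a^*a)$.

We first reduce to finite dimensions. The pairs $(a,\zeta)\in K$ with $a$ invertible and $m(a)\ge\varepsilon$ form a compact set, since $\|a^{-1}\|\le\varepsilon^{-1/2}$ on it. So there is a finite dimensional subspace $W\subset H$ containing $\xi$, with projection $p_W$, such that for all these pairs
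$$\|a(1-p_W)a^{-1}\zeta\|^2\le\varepsilon. \tag{1}$$

For each positive $b\in D$ some state takes the value $\min\operatorname{sp}(b)$ at $b$. That state comes within $\varepsilon$ of the minimum at all nearby positive elements. A finite partition of unity therefore gives

- a simplex $\Delta\subset\mathbb R^N$ with $0$ as a vertex,
- an affine map $\nu\mapsto\sigma_\nu$ from $\Delta$ to $S(D)$, and
- a continuous map $\mu:\{a^*a:(a,\zeta)\in K\}\to\Delta$,

such that
$$\sigma_{\mu(a^*a)}(a^*a)\le m(a)+\varepsilon. \tag{2}$$
Every state satisfies this inequality when $a^*a$ is within $\varepsilon/2$ of a scalar. Multiplying $\mu$ by a cutoff function, we may thus assume that $\mu$ vanishes on scalars. Extend $\sigma$ to $\mathbb R^N$ by means of a retraction onto $\Delta$.

Consider points $(t,r,y,v,\nu)$ with $t,r\in[0,1]$, $y\in\mathbb T$, $\nu\in\mathbb R^N$, and $v$ in the closed unit ball of $W$. At such a point, let $(a,\zeta)$ be the value of $F_t$ at
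$$\big(r,\ y,\ v,\ \omega_v+(1-\|v\|^2)\sigma_\nu\big).$$
By the definition of the inner product,
$$(1-\|v\|^2)\,\sigma_\nu(a^*a)+\|av+\zeta\|^2\ge4\varepsilon. \tag{3}$$
Let $Z$ be the closed set of points at which $a$ is invertible and $m(a)\ge\varepsilon$. Let $\Omega\subset Z$ be the open set on which, in addition, $m(a)>\varepsilon$ and $\|v\|<1$. On $Z$ we have $v\ne0$ and $0<r<1$, since $a\neq0$. Define
$$\Xi:Z\to W\oplus\mathbb R^N,\qquad \Xi=\big(v+p_Wa^{-1}\zeta,\ \nu-\mu(a^*a)\big).$$
At a zero of $\Xi$, we have $\nu\in\Delta$ and $av+\zeta=a(1-p_W)a^{-1}\zeta$. So (1), (2) and (3) give
$$(1-\|v\|^2)(m(a)+\varepsilon)\ge3\varepsilon .$$
Hence $\|v\|<1$ and $m(a)\ge2\varepsilon$. Thus *the zero set of $\Xi$ is a compact subset of $\Omega$.*

The circle acts freely on $\Omega$ by $v\mapsto zv$. This multiplies $a$ by $\bar z$, multiplies the first component of $\Xi$ by $z$, and fixes the second. So $\Xi$ is a continuous section of an oriented real vector bundle of rank $2\dim_{\mathbb C}W+N$ over the oriented manifold $\Omega/\mathbb T$. This manifold has dimension $2\dim_{\mathbb C}W+N+2$, and its boundary is given by $t\in\{0,1\}$. Also, $a$ defines a continuous map
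$$\bar a:\Omega/\mathbb T\to GL(D)/\mathbb T.$$

For $t$ near $0$ or $1$, the element $a^*a$ is a scalar and
$$\Xi=\Big(v+\frac{\xi}{(\lambda-1)\langle v,\xi\rangle},\ \nu\Big).$$
Represent each orbit by $v=\rho\xi+v^\perp$ with $\rho>0$ and $v^\perp\perp\xi$. The equation $\Xi=0$ becomes
$$\nu=0,\qquad v^\perp=0,\qquad \rho+\frac1{(\lambda-1)\rho}=0 .$$
The last equation has the single solution $\rho=2^{-1/2}$, $r=1/2$. There $m(a)=2$, so the solution lies in $\Omega$. At this point the $\rho$-derivative of the left side is $2$, and the $r$-derivative is nonzero and purely imaginary. So $\Xi$ is smooth and transverse to zero near the boundary. Its zero set meets each of $t=0$ and $t=1$ in one circle, parametrized by $y$. On the first circle $\bar a$ is the image of $\sqrt2\,g$, and on the second it is constant.

Approximate $\Xi$ by a smooth section transverse to zero, leaving it unchanged near the boundary. Make the approximation close enough that the zero set remains compact. That zero set is an oriented surface bounded by the two circles. Applying $\bar a$, we see that the image of $g$ is zero in $H_1(GL(D)/\mathbb T;\mathbb Z)$.

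The identity component of $GL(D)/\mathbb T$ is a topological group, so its first homology equals its fundamental group. By Fact 1.5(3) and the exact sequence of the fibration with fiber $\mathbb T$, that group is $K_0(D)/\mathbb Z[1_D]$. ∎

**2.5 Construction.** Let $A$ be a unital Kirchberg algebra and let $G$ be a countable abelian group. By Facts 1.5, we may choose $D$ in Construction 2.1 so that $(K_0(D),[1])=(G,0)$ and $A\subset\mathcal O_2\subset D$ unitally. Put
$$L=C\big([0,1],M_2(D+I)\big),$$
$$M=\{f\in C([0,1],M_2(I)):\ f(0)\in I\oplus0,\ f(1)=0\}.$$
Regard $d\in D$ as the constant function $d\oplus d$ in $L$. Then $DM+MD\subset M$. Define
$$J=C_0\big((0,1)\times\mathbb T,\,M\big),\qquad C=A+J\subset C([0,1]\times\mathbb T,\,L).$$
The algebra $C$ is separable, nuclear, unital and properly infinite. Evaluation at $r=0$ is a homomorphism $q:C\to A$ with kernel $J$, and it is the identity on $A$.

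The algebra $M$ is the mapping cone of the $KK$-equivalence $I\to M_2(I)$. So $M$ and $J$ are $KK$-equivalent to $0$, and $q$ is a $KK$-equivalence.

**2.6 Proposition.** *The group $G$ embeds in $N(C)$.*

*Proof:* The partial isometry $sP\in I$ implements an equivalence of $P$ and $P'$. So there is a path of projections $(P_\tau)_{0\le\tau\le1}$ in $M_2(I)$ from $P\oplus0$ to $P'\oplus0$. The formula
$$\tilde w(r)(\tau)=\big(1+(\lambda-1)P_\tau\big)\big(1+(\lambda-1)P_1\big)^*$$
defines a based loop $\tilde w$ of unitaries in $1+M$, with $\tilde w(r)(0)=w(r)\oplus1$. For a based loop $g$ in $U(D)$, set
$$c_g(r,y)=g(y)\,\tilde w(r)\,g(y)^*\,\tilde w(r)^* .$$
This is a unitary in $1+J$. Since $K_1(J)=0$, its class lies in $N(C)$. That class depends only on the class of $g$ in $\pi_1(U(D))=G$.

For two loops we have $c_{gh}=(gc_hg^*)c_g$. Reparametrize them so that, at each $y$, one of $g(y)$ and $h(y)$ is $1$. Then $gc_hg^*=c_h$. Since $G$ is abelian, we have defined a homomorphism $G\to N(C)$.

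Suppose that $c_g\in U_0(C)$. Elements of $C$ are diagonal at $\tau=0$, so taking the upper left entry there is a homomorphism. It gives a path of unitaries $u_t$ in $A+C_0((0,1)\times\mathbb T,I)$ from $gwg^*w^*$ to $1$. The sections
$$u_t(r,y)\,w(r)\,g(y)\xi$$
form a path from $F^g$ to $w(r)g(y)\xi$. The unit sphere of $H$ is simply connected. Contracting the loop $g(y)\xi$ to $\xi$ in it continues our path to $F^1$.

Every section on this path has length $1$ at every point. Each is the sum of a function in $C(\mathbb T,H)$ and a function in $C_0((0,1)\times\mathbb T,E^\gamma)$. Averaging over $\gamma$ shows that the invariant elements of $C(X,D\oplus H)$ are dense in $E^\gamma$. So each of these sections is a limit of elements of $\mathcal V$, uniformly in the norm of $E$.

We can therefore approximate the path to within $1/2$ by a piecewise linear path in $\mathcal V$ from $F^g$ to $F^1$. The new path is nonvanishing. Since $[1_D]=0$, Proposition 2.4 shows that the class of $g$ is zero. ∎

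**2.7 Lemma.** *The homomorphism $q:C\to A$ has the following properties.*

(a) *For $d\in C_+$ and $\varepsilon>0$, there are $x_1,\dots,x_k\in C$ with $\sum x_i^*x_i\le1$ and $\sum x_i^*dx_i\ge\|q(d)\|-\varepsilon$.*

(b) *There is a homotopy of unital homomorphisms $C\to A$ from $q$ to an injective homomorphism.*

*Proof:* Choose isometries $s_1,s_2,\dots\in A$ with orthogonal ranges.

(a) Since $A$ is purely infinite and simple, it contains an isometry $b$ with $b^*q(d)b\ge\|q(d)\|-\varepsilon/2$. The element $j=b^*(d-q(d))b$ lies in $J$. It is a continuous function on a compact space with values in $M_2(I)$, and the convergence in Lemma 2.2 is uniform on compact sets. Hence $\|\frac1k\sum_{i\le k}s_i^*js_i\|<\varepsilon/2$ for large $k$. Take $x_i=k^{-1/2}bs_i$.

(b) The projection $e=1-s_1s_1^*$ is nonzero and has trivial $K_0$-class. By Facts 1.5 there are unital embeddings
$$\kappa:C([0,1]\times\mathbb T,L)\to\mathcal O_2\subset eAe .$$
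For $c\in C$ and $\tau\in[0,1]$, put $c_\tau(r,y)=c(\tau r,y)$ and
$$\rho_\tau(c)=s_1q(c)s_1^*+\kappa(c_\tau).$$
This is a homotopy of unital homomorphisms $C\to A$, and $\rho_1$ is injective.

Moreover $\rho_0=\alpha\circ q$, where $\alpha(a)=s_1as_1^*+\kappa(a)$. Since $\kappa$ factors through $\mathcal O_2$, the endomorphism $\alpha$ has the same $KK$-class as $\mathrm{id}_A$. Theorem 1.4 gives a path $(u_t)$ with $\mathrm{Ad}(u_t)\circ\alpha\to\mathrm{id}_A$. So $q$ is homotopic to $\mathrm{Ad}(u_0)\circ\rho_0$, and hence to the injective homomorphism $\mathrm{Ad}(u_0)\circ\rho_1$. ∎

## 3. Passing to a simple algebra

Throughout this section, $C$ is any separable unital nuclear $C^*$-algebra, $A\subset C$ is a unital subalgebra, and $q:C\to A$ is a homomorphism which is the identity on $A$. We show that conditions (a) and (b) of Lemma 2.7 allow $C$ to be replaced by a simple algebra. By (a), every element outside $\ker q$ is full. By (b), the identity of $C$ can be deformed through almost multiplicative maps until it moves every nonzero element out of $\ker q$.

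The first lemma is a form of asymptotic homotopy lifting; compare [CS] and [Sh]. We prove the version that we need.

**3.1 Lemma.** *Let $(\pi_s)_{0\le s\le1}$ be a homotopy of unital homomorphisms $C\to A$ with $\pi_0=q$. Let $K\subset C$ be compact and let $\varepsilon>0$. Then there is a pointwise continuous path $(\varphi^\tau)_{0\le\tau\le1}$ of $(K,\varepsilon)$-multiplicative ucp maps $C\to C$ such that $\varphi^0=\mathrm{id}$ and $q\circ\varphi^1=\pi_1$.*

*Proof:* Let $(e_n)$ be an approximate identity for $\ker q$ which is quasicentral for $C$. Put $C_\infty=\ell^\infty(C)/c_0(C)$. There is a homomorphism $\Gamma:C([0,1],C)\to C_\infty$ sending $f\otimes c$ to the class of $(f(1-e_n)c)_n$. For $j\in\ker q$ it satisfies $\Gamma(h)j=h(0)j$ and $j\Gamma(h)=jh(0)$. Consequently
$$\Lambda^\tau(c)=\Gamma\big(s\mapsto\pi_{\tau s}(c)\big)+c-q(c)$$
is a homomorphism $C\to C_\infty$ for each $\tau$, and $\Lambda^0$ is the inclusion.

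Let $f_0,\dots,f_m$ be the piecewise linear partition of unity on $[0,1]$ with $f_i(l/m)=\delta_{il}$. Put $h_{i,n}=f_i(1-e_n)^{1/2}$ and
$$\chi_n^\tau(c)=h_{0,n}\,c\,h_{0,n}+\sum_{i=1}^m h_{i,n}\,\pi_{\tau i/m}(c)\,h_{i,n}.$$
These maps are ucp. Since $q(h_{i,n})=\delta_{im}$, we have $q\circ\chi_n^1=\pi_1$.

The class of $(\chi_n^\tau(c))_n$ in $C_\infty$ is given by the formula for $\Lambda^\tau(c)$, with the function $s\mapsto\pi_{\tau s}(c)$ replaced by its piecewise linear interpolant. For large $m$ it is therefore as close as we like to $\Lambda^\tau(c)$, uniformly for $\tau\in[0,1]$ and $c\in K\cup K^2$.

For fixed $m$, the maps $(\tau,c)\mapsto\chi_n^\tau(c)$ form an equicontinuous family. So we can choose $m$, and then $n$, such that every $\chi_n^\tau$ is $(K,\varepsilon)$-multiplicative. We can also require $\chi_n^0$ to be so close to the identity on $K\cup K^2$ that the segment from $\mathrm{id}$ to $\chi_n^0$ consists of $(K,\varepsilon)$-multiplicative maps. Follow this segment by the path $\chi_n^\tau$. ∎

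**3.2 Theorem.** *If $q$ satisfies conditions* (a) *and* (b) *of Lemma 2.7, then $C$ is unitally asymptotically homotopy equivalent to a simple separable unital nuclear $C^*$-algebra $B$.*

*Proof:* Let $\pi$ be the injective homomorphism in (b), and let $(c_l)$ be a dense sequence in $C$. We choose selfadjoint compact sets $K_n\subset C$, numbers $\varepsilon_n>0$, and paths of ucp maps $\varphi_n^\tau:C\to C$. Write $\varphi_n=\varphi_n^1$ and $\varphi_{m,n}=\varphi_{m-1}\circ\cdots\circ\varphi_n$, with $\varphi_{n,n}=\mathrm{id}$. We require the following.

(i) Each $\varphi_n^\tau$ is $(K_n,\varepsilon_n)$-multiplicative, $\varphi_n^0=\mathrm{id}$, and $q\circ\varphi_n=\pi$.

(ii) We have $\varepsilon_{n+1}\le\varepsilon_n/2$ and $\varphi_n^\tau(K_n)\subset K_{n+1}$ for all $\tau$. Also $\varphi_{n,k}(c_l)\in K_n$ for $k,l\le n$.

(iii) For each $c\in K_n$, with $d=\varphi_n(c^*c)$, there are $x_1,\dots,x_k\in C$ such that $d,\ x_i,\ dx_i\in K_{n+1}$ and
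$$\sum x_i^*x_i\le1,\qquad \sum x_i^*dx_i\ge\|c\|^2-\tfrac18,\qquad 4k\varepsilon_{n+1}\le\tfrac18 .$$

Given $K_n$ and $\varepsilon_n$, Lemma 3.1 provides (i). In (iii) we have $\|q(d)\|=\|c\|^2$, so (a) provides the $x_i$. By compactness, finitely many tuples serve for all $c\in K_n$. We can then choose $K_{n+1}$ and $\varepsilon_{n+1}$ to satisfy (ii) and (iii).

Define $\psi_n:C\to\ell^\infty(C)/c_0(C)$ by $\psi_n(c)=(\varphi_{m,n}(c))_{m\ge n}$. Then $\psi_n=\psi_{n+1}\circ\varphi_n$. Adding up the errors shows that $\varphi_m^\tau\circ\varphi_{m,n}$ and $\psi_n$ are $(K_n,2\varepsilon_n)$-multiplicative. Since $q\circ\varphi_n$ is an injective homomorphism, each $\varphi_n$ is completely isometric. So $\psi_n$ is a unital complete isometry, and $\psi_n^{-1}$ is ucp on $\psi_n(C)$.

Let $B$ be the closure of $\bigcup_n\psi_n(C)$. By (ii), the increasing union $B_0=\bigcup_n\psi_n(K_n)$ is dense in $B$. For $b,b'\in B_0$ and all large $n$,
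$$\big\|bb'-\psi_n\big(\psi_n^{-1}(b)\,\psi_n^{-1}(b')\big)\big\|\le2\varepsilon_n. \tag{4}$$
So $B$ is a separable unital $C^*$-algebra.

*$B$ is nuclear.* Given a finite subset of $\psi_n(C)$, choose ucp maps $S:C\to M_k$ and $T:M_k\to C$ with $T\circ S$ close to the identity on its preimage. By Arveson's theorem, $S\circ\psi_n^{-1}$ extends to a ucp map $\tilde S:B\to M_k$. Then $\psi_n\circ T\circ\tilde S$ is close to the identity on the given set.

*$B$ is simple.* Let $b\in B$ have norm $1$. For large $n$ there is $c\in K_n$ with $\|c\|^2>7/8$ and $\|b^*b-\psi_n(c^*c)\|<1/8$. Take $d$ and $x_i$ as in (iii), and put $z_i=\psi_{n+1}(x_i)$. The Schwarz inequality gives $\sum z_i^*z_i\le1$. Since $\psi_{n+1}(d)=\psi_n(c^*c)$, we also have
$$\|z_i^*\psi_n(c^*c)z_i-\psi_{n+1}(x_i^*dx_i)\|\le4\varepsilon_{n+1}.$$
Therefore $\sum z_i^*b^*bz_i\ge\|c\|^2-3/8>1/2$, and $b$ is full.

*The equivalence.* For integers $m\ge1$ and $0\le\tau\le1$, put
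$$\alpha_{m+\tau}=\psi_{m+1}\circ\varphi_m^{1-\tau}:C\to B,\qquad \beta_{m+\tau}=\varphi_m^\tau\circ\psi_m^{-1}:\psi_m(C)\to C .$$
The formulas are consistent at integers, where $\alpha_m=\psi_m$ and $\beta_m=\psi_m^{-1}$. For $s\ge m$ the map $\alpha_s$ is $(K_m,2\varepsilon_m)$-multiplicative, so $\alpha$ is an asymptotic morphism.

For $b\in\bigcup_n\psi_n(C)$, the element $\beta_t(b)$ is defined for all large $t$. By continuity, $\beta$ extends to a ucp map $B\to C_b([1,\infty),C)/C_0([1,\infty),C)$. It is multiplicative, by (4) and the $(K_n,2\varepsilon_n)$-multiplicativity of $\varphi_m^\tau\circ\varphi_{m,n}$. Any family of ucp maps representing $\beta$ agrees asymptotically with the formula above, uniformly on compact subsets of each $\psi_n(C)$. So we may use that formula to compute composites.

For $b\in B_0$ and large $t$, we have $\beta_t(b)\in K_{\lceil t\rceil}$. Hence $\alpha_s\circ\beta_t$ is asymptotically multiplicative as $t\to\infty$, uniformly for $s\ge\lceil t\rceil$. Any two curves $(s,t)$ going to infinity in this region give homotopic asymptotic morphisms: first raise both $s$-coordinates to a common large function, then interpolate the $t$-coordinates. So $\alpha\circ\beta$ is represented by the staircase curve
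$$\cdots\to(m,m)\to(m+1,m)\to(m+1,m+1)\to\cdots.$$
Along the $m$-th step, $\alpha_s\circ\beta_t=\psi_{m+1}\circ\varphi_m^\tau\circ\psi_m^{-1}$, where $\tau$ runs from $1$ to $0$ and back. Shrinking all these excursions simultaneously to $\tau=1$ gives a homotopy to $\mathrm{id}_B$.

Similarly, $\beta_t\circ\alpha_s$ is $(K_n,2\varepsilon_n)$-multiplicative for $s\ge n$ and $t\ge\lceil s\rceil$. So $\beta\circ\alpha$ is represented by the staircase $(m,m)\to(m,m+1)\to(m+1,m+1)$. Along its $m$-th step, $\beta_t\circ\alpha_s=\varphi_m^\tau$, where $\tau$ runs from $0$ to $1$ and back. Shrinking to $\tau=0$ gives a homotopy to $\mathrm{id}_C$. ∎

## 4. Classification and examples

We now identify the obstruction to the strong form of the Lin–Phillips theorem, and then realize it in simple nuclear algebras. The implication from (1) to (2) below adapts Proposition 5.4 of [BRR], which treats $K_1$-injective targets.

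**4.1 Theorem.** *Let $B$ be a unital $C^*$-algebra, and let $\varphi,\psi:\mathcal O_\infty\to B$ be unital homomorphisms. The following are equivalent.*

1. *$\delta(\varphi,\psi)=1$.*
2. *$\varphi$ and $\psi$ are homotopic.*
3. *There is a continuous path of unitaries $(u_t)_{t\ge0}$ with $u_0=1$ and $\mathrm{Ad}(u_t)\circ\varphi\to\psi$ pointwise.*
4. *$\varphi$ and $\psi$ are approximately unitarily equivalent via unitaries in $U_0(B)$.*

*For fixed $\varphi$, the map $\psi\mapsto\delta(\varphi,\psi)$ is a bijection from the set of equivalence classes onto $N(B)$.*

*Proof:* Assume (1). By Lemma 1.2(1) there is a unitary $u$ with trivial $K_1$-class such that $u\varphi(t_j)=\psi(t_j)$ for $j=1,2$. Its class is $\delta(\varphi,\psi)$, so $u\in U_0(B)$. Multiply all the $\varphi(t_j)$ on the left by a path from $1$ to $u$. This is a homotopy from $\varphi$ to a homomorphism $\varphi_2$ which agrees with $\psi$ on $t_1$ and $t_2$.

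Suppose that $\varphi_n$ agrees with $\psi$ on $t_1,\dots,t_n$, where $n\ge2$. Put $e=\psi(1-\sum_{j<n}t_jt_j^*)$, and apply Lemma 1.2(1) in $eBe$ to the partial isometry
$$\psi(t_nt_n^*)+\psi(t_{n+1})\varphi_n(t_{n+1})^*.$$
The resulting unitary $u$ commutes with $\psi(t_nt_n^*)$, so it lies in $U_0(eBe)$ by Lemma 1.2(2). Multiply the generators on the left by a path from $1$ to $u+1-e$ in $U(eBe)+1-e$. This homotopy is constant on $t_1,\dots,t_{n-1}$. It ends at a homomorphism $\varphi_{n+1}$ which agrees with $\psi$ on $t_1,\dots,t_{n+1}$.

Concatenate all these homotopies over $[0,1)$. The image of each $t_j$ is eventually equal to $\psi(t_j)$, so the path extends continuously to $\psi$. This proves (2).

Assume (2), and regard the homotopy as a homomorphism $\Phi:\mathcal O_\infty\to C([0,1],B)$. Theorem 1.4 gives a path of unitaries $v_t\in C([0,1],B)$ with $\mathrm{Ad}(v_t)\circ\varphi\to\Phi$, where $\varphi$ is viewed as constant on $[0,1]$. Then $u_t=v_t(1)v_t(0)^*$ lies in $U_0(B)$, and $\mathrm{Ad}(u_t)\circ\varphi\to\psi$. Prefixing a path from $1$ to $u_0$ gives (3).

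Clearly (3) implies (4). If (4) holds, then $\varphi(t_1t_1^*)$ and $\psi(t_1t_1^*)$ are homotopic projections, which gives (1). The last assertion now follows from the identities after Definition 1.3. ∎

For purely infinite simple $B$, the group $N(B)$ is trivial [Cu], and we recover the unital theorem of [LP] in its strong form. The next theorem shows what happens when $B$ is only assumed to be infinite and simple.

**4.2 Theorem.** *Let $A$ be a unital Kirchberg algebra and let $G$ be a countable abelian group. There is a simple, separable, nuclear, properly infinite unital $C^*$-algebra $B$ such that:*

1. *there is an invertible element of $KK(A,B)$ taking $[1_A]$ to $[1_B]$;*
2. *$N(B)$ contains a subgroup isomorphic to $G$.*

*Consequently, every unital homomorphism $\mathcal O_\infty\to B$ has a family of unitary conjugates, indexed by $G$, no two of which are homotopic or approximately unitarily equivalent via $U_0(B)$.*

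*Proof:* Let $C$ be the algebra of Construction 2.5. By Lemma 2.7 and Theorem 3.2, it is unitally asymptotically homotopy equivalent to a simple separable unital nuclear algebra $B$.

Apply $\alpha_t$, for large $t$, to two isometries in $C$ with orthogonal ranges. The images can be perturbed to isometries with orthogonal ranges ([LP], Lemma 1.3). So $B$ is properly infinite.

The unital homomorphism $q:C\to A$ is a $KK$-equivalence, so 1.6 gives (1). By 1.6 we also have $N(B)\cong N(C)$, so Proposition 2.6 gives (2). For the last statement, conjugate by unitaries representing the elements of $G$, and apply Theorem 4.1. ∎

**4.3 Corollary.** *Let $G_0$ and $G_1$ be countable abelian groups, and let $g_0\in G_0$. There is a simple separable nuclear properly infinite unital $C^*$-algebra $B$, satisfying the Universal Coefficient Theorem, such that*
$$(K_0(B),[1_B],K_1(B))\cong(G_0,g_0,G_1)$$
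*and $N(B)$ contains a copy of every countable abelian group.*

*Proof:* Let $A$ be a unital Kirchberg algebra which satisfies the Universal Coefficient Theorem and has this invariant ([Rr], Section 4.3). Apply Theorem 4.2 with $G=\bigoplus_{\mathbb N}(\mathbb Q\oplus\mathbb Q/\mathbb Z)$, in which every countable abelian group embeds. ∎

The following consequences sharpen the first two parts of Corollary 3.4 of [RRT].

**4.4 Corollary.**

1. *The unitary group of the unital free product $\mathcal O_\infty*\mathcal O_\infty$ has infinitely many components. In fact, the invariant $\delta(\iota_1,\iota_2)$ of the two canonical inclusions has infinite order.*
2. *There is a locally trivial bundle over the circle, with simple nuclear properly infinite fiber, whose section algebra is not properly infinite.*

*Proof:* Take $B$ as in Theorem 4.2 with $G=\mathbb Z$, and let $u$ represent an element of infinite order in $N(B)$.

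(1) Let $\varphi:\mathcal O_\infty\to B$ be unital. The pair $(\varphi,\mathrm{Ad}(u)\circ\varphi)$ defines a homomorphism $\mathcal O_\infty*\mathcal O_\infty\to B$. It takes $\delta(\iota_1,\iota_2)$ to the class of $u$.

(2) Consider $\{f\in C([0,1],B):f(1)=uf(0)u^*\}$. If this algebra were properly infinite, it would contain $\mathcal O_\infty$ unitally. That would give a homotopy from some $\varphi$ to $\mathrm{Ad}(u)\circ\varphi$, contradicting Theorem 4.1. ∎

The degree argument gives only a lower bound for $N(B)$. We have not computed this group exactly, and we leave open which countable groups are isomorphic to $N(B)$ for a simple nuclear properly infinite algebra $B$.

## References

[BK] B. Blackadar and E. Kirchberg, *Generalized inductive limits of finite-dimensional $C^*$-algebras*, Math. Ann. 307 (1997), 343–380.

[BRR] E. Blanchard, R. Rohde and M. Rørdam, *Properly infinite $C(X)$-algebras and $K_1$-injectivity*, J. Noncommut. Geom. 2 (2008), 263–282.

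[CH] A. Connes and N. Higson, *Déformations, morphismes asymptotiques et $K$-théorie bivariante*, C. R. Acad. Sci. Paris Sér. I 311 (1990), 101–106.

[CS] J. R. Carrión and C. Schafhauser, *An asymptotic homotopy lifting property*, arXiv:2311.06677.

[Cu] J. Cuntz, *$K$-theory for certain $C^*$-algebras*, Ann. of Math. 113 (1981), 181–197.

[DD] J. Dixmier and A. Douady, *Champs continus d'espaces hilbertiens et de $C^*$-algèbres*, Bull. Soc. Math. France 91 (1963), 227–284.

[Ga] J. Gabe, *Classification of $\mathcal O_\infty$-stable $C^*$-algebras*, Mem. Amer. Math. Soc. 293 (2024); arXiv:1910.06504.

[KP] E. Kirchberg and N. C. Phillips, *Embedding of exact $C^*$-algebras in the Cuntz algebra $\mathcal O_2$*, J. reine angew. Math. 525 (2000), 17–53.

[LP] H. Lin and N. C. Phillips, *Approximate unitary equivalence of homomorphisms from $\mathcal O_\infty$*, arXiv:funct-an/9506008.

[Ph] N. C. Phillips, *A classification theorem for nuclear purely infinite simple $C^*$-algebras*, Doc. Math. 5 (2000), 49–114.

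[Rr] M. Rørdam, *Classification of nuclear, simple $C^*$-algebras*, Encyclopaedia Math. Sci. 126, Springer, 2002.

[RRT] A. G. Ravnanger, M. Rørdam and R. Toyota, *Proper infiniteness does not imply $K_1$-injectivity*, arXiv:2612.11305.

[Sh] T. Shulman, *Homotopy lifting, asymptotic homomorphisms, and traces*, arXiv:2508.00125.

[To] A. S. Toms, *A simple $C^*$-algebra which is not $K_1$-injective*, arXiv:2609.09535.

[Zh] S. Zhang, *On the homotopy type of the unitary group and the Grassmann space of purely infinite simple $C^*$-algebras*, $K$-Theory 24 (2001), 203–225.
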